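\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\FM}{\mathbb{FM}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Fock}{\mathsf{Fock}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\age}{age}
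\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Symplectic quotients: descendents and Fourier-Mukai]{The McKay correspondence for symplectic quotients: descendents and Fourier-Mukai}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pandharipande and Tseng showed that analytic continuation from the Hilbert scheme of points of $\CC^2$ to the symmetric product agrees, via Iritani's integral structure, with the derived McKay equivalence. We prove the same for every irreducible symplectic quotient singularity known to have a projective crepant resolution: the symmetric groups, the wreath products of all ADE types, and the two exceptional groups. The result holds for every such resolution and every Procesi bundle on it. The first Chern class of the bundle determines the path of continuation.
\end{abstract}

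\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
Let $G$ be a finite group of symplectic automorphisms of a vector space $V$ of dimension $2n$. The orbifold $X=[V/G]$ is a crepant resolution of $V/G$. Suppose there is also a projective crepant resolution
$$\pi:Y\to V/G$$
by a variety. Bezrukavnikov and Kaledin \cite{BK} proved that $X$ and $Y$ are derived equivalent. Iritani's form of the crepant resolution conjecture \cite{I1,I2} predicts that the two quantum differential equations are related by analytic continuation, and that a derived equivalence gives the resulting map on solutions.

Pandharipande and Tseng \cite{PT} proved the prediction for $Y=\Hilb^n(\CC^2)$ by comparing the connection matrix of \cite{OP2} with Haiman's calculations. It is also known for surfaces of type A, which are toric \cite{CIJ}, and has recently been proven for surfaces of type D by Brini and Ma \cite{BrM}. Results which do not involve the integral structure include the comparison of divisor operators for symmetric products in type A \cite{BG,Ch,ZZ} and the ring isomorphism at the orbifold point for ADE surfaces \cite{LP}.

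We prove the prediction for every $Y$ in each of the following cases:
\begin{enumerate}
\item[(A)] $V=\h\oplus\h^*$ and $G\subset GL(\h)$. Included are $S_n$, $\ZZ_\ell\wr S_n$, and the Shephard-Todd group $G_4$.
\item[(B)] $V=(\CC^2)^n$ and $G=F\wr S_n$, where $F\subset SL_2(\CC)$ is of type D or E and $n\geq 1$.
\item[(C)] $V=\CC^4$ and $G=Q_8\times_{\ZZ_2}D_8$, of order 32.
\end{enumerate}
The list contains every symplectically irreducible $G$ for which $Y$ exists, with the possible exception of 45 groups in dimension 4 which are left undecided in \cite{BST} and are not expected to admit resolutions.

In case (A), the torus $\T=(\CC^*)^2$ acts with weights $t_1$ on $\h$ and $t_2$ on $\h^*$, and we set $\hbar=t_1+t_2$. In cases (B) and (C), $\T=\CC^*$ acts on $V$ with weight $t$, and $\hbar=2t$.

\subsection{Descendent correspondence}
A {\em Procesi bundle} is a $\T$-equivariant vector bundle $P$ on $Y$ with an equivariant isomorphism of $\CC[V]^G$-algebras $\mathrm{End}(P)\cong\CC[V]\rtimes G$, such that
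$$\mathrm{Ext}^{>0}(P,P)=0\,,\qquad P^G=\cO_Y\,.$$
Procesi bundles exist by \cite{BK}, and are not unique \cite{Lo}. To each we associate the point
$$\tau_P=2\pi iB\,,\qquad B=\frac{c_1^\T(P^*)}{|G|}\in H^2_\T(Y)\,.$$

The genus 0 descendent invariants of $Y$ and $X$ define fundamental solutions $\sL^Y(\tau)$ and $\sL^X(x)$ of the quantum differential equation (QDE)\footnote{We use the conventions of \cite{CIJ}. Our $z$ is $-z$ in \cite{PT}.}
$$z\,\partial_v\sL=-v\star\sL\,.$$
Here $\tau\in H^2_\T(Y)$ and $x\in H^2_{\mathrm{CR},\T}(X)$. The normalizations are $\sL^X(0)=1$ and
$$\sL^Y=\Lambda(q)\,e^{-\tau/z}\,,\qquad \Lambda(0)=1\,,\qquad q^d=e^{\tau\cdot d}\,.$$

\begin{thm}\label{thm1}
In cases {\rm (A)--(C)}, let $Y$ be any projective crepant resolution and $P$ any Procesi bundle. The QDE of $Y$ continues analytically along the ray $\tau_P-s\omega$, for $\omega$ ample and $\infty>s\geq0$. Let $\sK=\sL^Y(\tau_P)$. There is a graded isometry
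$$\sC:H^*_\T(Y)\to H^*_{\mathrm{CR},\T}(X)\,,\qquad \sC(1)=1\,,$$
which is $H^*_\T(\mathrm{pt})$-linear, is independent of $z$, and satisfies
$$\sC\,\sL^Y(\tau_P+\sC^{-1}x)=\sL^X(x)\,\sC\sK\,.$$
\end{thm}

A formula for $\sC$ in terms of $P$ is given in Lemma \ref{basic}.

\subsection{Fourier-Mukai}
The bundle $P$ defines an equivalence
$$\FM=R\Gamma(P\otimes-):D^b_\T(Y)\to D^b_\T(X)\,.$$
For both spaces, Iritani's integral structure \cite[Section 3.1]{CIJ} is the map from $K$-theory to the multi-valued Givental space $\widetilde{\mathcal H}$ given by
$$\Psi(\cF)=z^{-\mu}z^{c_1^\T}\big(\Gamma\cup\Ch\cF\big)\,,\qquad \Ch=(2\pi i)^{\deg_0/2}\,\mathrm{inv}^*\,\widetilde{\ch}\,.$$
Here $\mu$ is the grading operator, $\Gamma$ is the Gamma class, $\deg_0$ is the degree without age shift, and $\mathrm{inv}$ is the involution of the inertia stack. Our main result identifies $\sK$.

\begin{thm}\label{thm2}
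For every $Y$ and $P$ as in Theorem \ref{thm1}, we have a commutative diagram
$$\xymatrix{K_\T(Y)\ar[r]^{\FM}\ar[d]_{\Psi^Y}&K_\T(X)\ar[d]^{\Psi^X}\\ \widetilde{\mathcal H}^Y\ar[r]^{\sC\sK}&\widetilde{\mathcal H}^X\,.}$$
\end{thm}

For Haiman's bundle on $\Hilb^n(\CC^2)$, the point $\tau_P$ lies over $q=-1$, and Theorem \ref{thm2} is \cite[Theorem 4]{PT}. As there, $\sK$ is determined by the QDE in the divisor directions. We make no claim about higher genus.

\subsection{Plan of the proof}
We study the ratio of the two sides of the diagram as a function of the equivariant parameters. That such a connection matrix can be determined from its poles and growth is an idea of Okounkov and Pandharipande \cite{OP2}. In Section \ref{sec:qde}, we remove the poles by a fractional version of the shift operators of \cite{BMO,MO,I3}. A related cancellation appears in \cite{AO}. In case (A), a torus preserving the symplectic form controls the growth (Section \ref{sec:A}).

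No such torus exists in cases (B) and (C). In Section \ref{sec:flops}, we show that the ratio is unchanged by flops. Diagrams for flops of this kind have been announced by Bezrukavnikov and Okounkov, see \cite[Section 0.3]{PT}, and we prove what we need. For surfaces and for case (C), flop invariance makes the ratio unitary for imaginary $t$, which gives the missing bound (Section \ref{sec:unit}). This step is modelled on the role of the bar involution for Lusztig's canonical bases, as in \cite{BM}. Wreath products are treated in Section \ref{sec:wreath}.

\section{Quantum differential equations}\label{sec:qde}

\subsection{The differential equation}
We set $z=1$, since $z$ can be recovered from the grading. {\em Degree} will mean half the age-shifted cohomological degree. Equivariant classes are viewed as functions of $t\in\mathrm{Lie}\,\T$.

By \cite{BMO}, quantum multiplication by a divisor $v$ on $Y$ has the form
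\begin{equation}\label{bmo}
v\star{}=v\cup{}+\hbar\sum_{d>0}(v\cdot d)\,q^dN_d\,,\qquad N_d1=0\,,
\end{equation}
where $N_d$ is the Lagrangian cycle in $Y\times_{V/G}Y$ defined by the reduced virtual class.

Let $s_Y(\cF)=\sL^Y(\Gamma_Y\Ch\cF)$, and define $s_X$ in the same way. Suppose $V$ is decomposed into lines on which $\T$ has weights $w_j$ and $g\in G$ acts by $e^{2\pi if_j}$, with $0\leq f_j<1$. For a representation $\rho$ of $G$,
\begin{equation}\label{sX}
s_X(\cO\otimes\rho)\big|_{x=0}=\sum_{[g]}\chi_\rho(g^{-1})\prod_j\Gamma(1-f_j+w_j)\,1_g\,.
\end{equation}
In particular, $s_X(0)^{-1}$ is entire in $t$. We write
$$E_\rho=\FM^{-1}(\cO\otimes\rho)=(P^*\otimes\rho)^G,\qquad \sU(\tau)=s_Y(\tau)\circ\FM^{-1}\circ s_X(0)^{-1}.$$
Let $\iota$ multiply classes of degree $k$ by $(-1)^k$, so $\iota(t)=-t$.

\begin{lem}\label{basic}
The operator $\sU(\tau)$ preserves the pairing $(\iota\,\cdot,\cdot)$. Its expansion at $t=0$ is the sum of a graded isometry $\sC^{-1}$ and terms which raise degree. Moreover,
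$$\sC^{-1}1_g=\frac{(2\pi i)^{\age g}}{|Z_G(g)|\prod_j\Gamma(1-f_j)}\sum_\rho\chi_\rho(g)\ch_{\age g}(E_\rho)$$
is supported over the image of $V^g$, and
\begin{equation}\label{unit}
\sU(\tau)1=1-(\tau-\tau_P)+\text{terms of degree at least }2\,.
\end{equation}
\end{lem}

\begin{proof}
On both spaces, $(\iota s(\cF),s(\cF'))$ is $(2\pi i)^{2n}e^{-\pi in\hbar}$ times the equivariant Euler pairing \cite[Section 3]{CIJ}, and $\FM$ preserves the latter.

The class $\sum_\rho\chi_\rho(g)E_\rho$ is the trace of $g^{-1}$ on $P^*$, which is pushed forward from a $G$-equivariant sheaf on $Y\times_{V/G}V$. By localization, the class is supported over $V^g$. Since $\pi$ is semismall, the support has codimension at least $\age g$. Hence $\sU$ does not lower degree, and \eqref{sX} gives the formula for its leading part. The leading part is an isometry because $\sU$ preserves the pairing.

Finally, $\sL^Y=1-\tau-\hbar\sum q^dN_d+\cdots$. Equation \eqref{unit} follows from $N_d1=0$, the definition of $\tau_P$, and $c_1^\T(Y)=n\hbar$.
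\end{proof}

For $x$ in the span of the $1_g$ of age 1, define
$$\sM(t,x)=\sC\,\sU(\tau_P+\sC^{-1}x)\,.$$
We will often identify $x$ with $\sC^{-1}x$. Theorems \ref{thm1} and \ref{thm2} follow from the statement
\begin{equation}\label{goal}
\text{\em the QDE is regular on }\tau_P+H^2(Y,\RR),\ \text{\em and }\ \sM(t,x)=\sL^X(x)\,.
\end{equation}

\subsection{Solutions for the orbifold}
Using the basis $\prod_jw_j^{-f_j}\,1_g$, we identify the cohomology of $X$ with class functions on $G$. The functions $g\mapsto\chi_\rho(g^{-1})$, for irreducible $\rho$, form a basis which we denote by $\{\rho\}$. It is orthonormal up to a common factor. Then
$$s_X(\cO\otimes\rho)\big|_{x=0}=\prod_j\Gamma(1+w_j)\cdot\Delta\rho\,,\qquad \Delta(g)=\prod_jw_j^{f_j}\frac{\Gamma(1-f_j+w_j)}{\Gamma(1+w_j)}\,.$$
We also write $\Delta=1+O(1/w)$ for the Stirling expansion.

By quantum Riemann-Roch \cite{Ts}, the Givental cone of $X$ is obtained from that of $BG$ by applying $\Delta$ and a scalar. The cone of $BG$ is a product of cones of a point, one for each $\rho$ \cite{JK}. Let $x$ range over all classes which are homogeneous of degree 1, with denominators in $t$ allowed. Comparing tangent spaces to the cones gives a formal change of coordinates $x\mapsto u(x)$, where $u$ is diagonal in the basis $\{\rho\}$ and of degree 1 in $t$, such that
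\begin{equation}\label{qrr}
\sL^X(x)\,\Delta\,e^{u(x)}\ \text{ has no terms of positive degree in }t\,.
\end{equation}

When $\T=\CC^*$, an operator of degree $k$ is $t^k$ times a constant matrix. We then have
\begin{equation}\label{conical}
d\sM=-tA\,\sM\,,\quad \sM(0,x)=1\,,\quad \sM(-t,x)^{T}\,\sM(t,x)=1\,,
\end{equation}
where $A$ is a symmetric matrix of 1-forms, independent of $t$, with $A_v1=v$.

\begin{lem}\label{recog}
Let $\T=\CC^*$ and $\sM(t,0)=1$. Restrict $x$ to a linear subspace and expand formally in $x$. Either of the following conditions implies $\sM=\sL^X$ on the subspace.
\begin{enumerate}
\item[(i)] $\sM\Delta e^{tu(x)}$ has no positive powers of $t$ for some $u(x)$ which is diagonal in the basis $\{\rho\}$ and vanishes at $0$.
\item[(ii)] The $A_v(0)$ are diagonal in the basis $\{\rho\}$ with simple joint spectrum, and $(\sM\Delta)(t+1)\cdot(\sM\Delta)(t)^{-1}$ has no positive powers of $t$.
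\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $x'$ be the point with coordinates $tu(x)$ in \eqref{qrr}. At each order in $x$, the ratio $\sM(t,x)\sL^X(x')^{-1}$ is a polynomial in $t$ without positive powers. The ratio is therefore equal to its value $1$ at $t=0$. Applying the two differential equations to the unit gives $dx'=dx$.

(ii) Simplicity of the spectrum provides a formal solution $Re^{-tu(x)}$, with $R=R_0+R_1/t+\cdots$, $R_0(0)=1$, and $u(0)=0$. So $\sM\Delta=Re^{-tu}J(t)$ for a series $J=1+O(1/t)$. By hypothesis, $e^{-tu}J(t+1)J(t)^{-1}e^{tu}$ has no positive powers of $t$. The entries of $u$ are distinct, so $J(t+1)J(t)^{-1}$ is diagonal. This ratio determines $J$ recursively. Hence $J$ is diagonal, and (i) applies.
\end{proof}

\subsection{Poles}
Call $t'\in\mathrm{Lie}\,\T$ {\em nonresonant} if no character of $\T$ takes a nonzero rational value at $t'$. The {\em attracting set} of a rational cocharacter $\sigma$ is the preimage in $Y$ of the locus in $V/G$ where $\lim_{s\to0}\sigma(s)$ exists.

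\begin{lem}\label{poles}
If $t'$ is nonresonant and $\cF$ is supported on the attracting set of $\sigma$, then $s_Y(\cF)$ is holomorphic at $t'+\sigma$. For $\T=\CC^*$, we have
$$s_Y(t+1)=\mathbb S(t)\,s_Y(t)\,,$$
where $\mathbb S$ is polynomial in $t$ and raises degree by at most $2n$.
\end{lem}

Before convergence in $q$ is known, the first claim means that the polar part vanishes term by term.

\begin{proof}
Let $m\sigma$ be integral and $\gamma=e^{2\pi i\sigma}$. Consider $\PP^1$ with a $\ZZ_m$-point at $\infty$, and the rotation action with parameter $z=1$. Form the $Y$-bundle for which the line bundle associated to a character $w$ has degree $-w(\sigma)$ and weights $w(t)$ and $w(t-\sigma)$ at $0$ and $\infty$. The virtual classes of the spaces of stable sections define an operator
$$\mathbb S=\sum_dq^d\,\mathrm{ev}_{0*}\mathrm{ev}_\infty^*$$
from the localized cohomology of $Y^\gamma$ to that of $Y$.

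We localize as in \cite{I3}. A fixed section is a constant section in $Y^\T$ with bubbles over $0$ and $\infty$. The constant section has Novikov weight $e^{-\tau(\sigma)}$, and each normal Chern root $w$ contributes
$$\frac{\Gamma(1+w(t))}{\Gamma(1-f+w(t-\sigma))}\,,\qquad f=\lceil w(\sigma)\rceil-w(\sigma)\,.$$
The bubbles over $0$ give $\Lambda$. Those over $\infty$ give the analogous 2-point series $\Lambda_\gamma=1+O(q)$ for the sector $Y^\gamma$ of $[Y/\ZZ_m]$. Let $\Gamma_\gamma$ and $\Ch_\gamma$ be the Gamma class and Chern character on this sector. We obtain
$$s_Y(\cF)(t)=\mathbb S\Big(\Lambda_\gamma^{-1}e^{-\tau}\,\Gamma_\gamma\Ch_\gamma\cF\Big)(t-\sigma)\,.$$

The class in parentheses is holomorphic at $t'$ by nonresonance, and is supported on the attracting set. To show that its image is holomorphic at $t=t'+\sigma$, we need only check that $\mathrm{ev}_0$ is proper on the sections which are fixed by the vector field $(t,1)$ and meet the attracting set over $\infty$.

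Embed $V/G$ in a representation of $\T$. A coordinate of weight $w$ of a fixed section is a monomial of degree $l$, where $0\leq l\leq-w(\sigma)$ and $w(t)+l=0$. Nonresonance forces $l=-w(\sigma)$, so the coordinate is determined by its value at $\infty$. That value is zero if $w(\sigma)<0$. Hence only the constant coordinates, with $w(\sigma)=0$, can be nonzero. Since $\pi$ is proper, so is $\mathrm{ev}_0$.

For $\T=\CC^*$ and $\sigma=1$, all sections lie in $\pi^{-1}(0)$. Then $\mathbb S$ is polynomial, and is homogeneous of degree $\sum_ww(\sigma)=2n$ before $z$ is set to 1.
\end{proof}

\begin{lem}\label{order}
Suppose \eqref{bmo} converges and continues to $\tau$. In case {\rm (A)}, fix $\hbar$. If $\sU(\tau)$ is entire in the remaining parameter, then it has finite order. In case {\rm (A)}, the order is at most $1$.
\end{lem}

\begin{proof}
Grade $\Lambda$ by the degree $k$ with respect to an integral ample class $\omega$. The recursion for $\Lambda$ requires inverting $k+\mathrm{ad}\,\omega$. The inverses have poles in finitely many arithmetic progressions. On circles of radius $R$ at a fixed distance from these, their norms are at most $cR^N/k$. In case (A), the fixed points are isolated (see Section \ref{fibers}), so $N=1$, and the operators $\hbar N_d$ are bounded in $R$. The method of majorants gives $\log\|\Lambda\|=O(R^{N+1})$ for small $q$, and $O(R)$ in case (A). Continuation to $\tau$ costs a factor $e^{O(R)}$, and the Gamma factors cost $e^{O(R\log R)}$.
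\end{proof}

\section{Complex reflection groups}\label{sec:A}

\subsection{Fibers of the Procesi bundle}\label{fibers}
We consider case (A), and write
$$t_1=a+\hbar/2\,,\qquad t_2=-a+\hbar/2\,,\qquad\sigma=(1,-1)\,,\qquad\zeta=e^{2\pi ia}\,.$$
The fixed locus $Y^\sigma$ is symplectic and lies in the isotropic variety $\pi^{-1}(0)$, so is finite. The tangent weights at a fixed point $p$ form pairs $w,\hbar-w$ with $w(\sigma)>0$. Products over $w$ will run over these $n$ positive weights. Let $m_p=\sum_ww(\sigma)$. Classes on $Y$ will be described by their restrictions to the fixed points.

The classes $\cF_\lambda=\FM^{-1}(\cO_\h\otimes\lambda)$, for $\lambda$ irreducible, are supported on the attracting set of $\sigma$. By the Koszul resolution, they are orthonormal for the Euler pairing at $\hbar=0$. Hence, at $\hbar=0$, the square matrix
$$\Ch\cF_\lambda|_p\Big/\prod_w(1-\zeta^{w(\sigma)})$$
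is unitary for $|\zeta|=1$. Its entries then have no poles on the circle, so lie in $\ZZ[\zeta^{\pm1}]$. By Parseval's identity, each row has just one nonzero entry, which is a monomial. We obtain a bijection $p\mapsto\lambda(p)$ and identities of $\sigma$-graded characters\footnote{Compare Gordon's formula for simple modules of restricted Cherednik algebras \cite{Go}. The resulting degree bounds are those familiar from $K$-theoretic stable envelopes.}
$$P^*_p\otimes\sum_k(-\zeta)^k{\textstyle\bigwedge^k}\h=\zeta^{b_p}\,\lambda(p)^*\prod_w(1-\zeta^{w(\sigma)})\,.$$
So the extreme $\sigma$-weights of $P_p^*$ are $b_p$ and $b_p+m_p-n$. Both extreme weight spaces are irreducible for $G$, and therefore each has a single $\T$-weight. The graded dimension is palindromic, so $B|_p(\sigma)=b_p+(m_p-n)/2$.

For arbitrary $\hbar$, define
$$\Theta_{p\lambda}=\frac{e^{\pi int_2-\tau_P|_p}\,\Ch\cF_\lambda|_p}{\prod_w\sin\pi(w-\hbar)}\,.$$
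The exponents of $\zeta$ in the numerator lie in $[-m_p/2,m_p/2]$, and the endpoints occur only for $\lambda=\lambda(p)$. We conclude:
\begin{enumerate}
\item[$\bullet$] $\Theta$ is periodic in $a$, and $\Theta_{p\lambda(p)}$ is a nonzero constant at $\hbar=0$.
\item[$\bullet$] As $\im a\to\pm\infty$, $\Theta_{p\lambda(p)}$ tends to this constant times an exponential $e^{\kappa\hbar}$.
\item[$\bullet$] The other entries vanish at $\hbar=0$, and decay exponentially as $\im a\to\pm\infty$.
\end{enumerate}
By the reflection formula,
\begin{equation}\label{Yside}
e^{\pi int_2}s_Y(\cF_\lambda)(\tau_P+x)=\Lambda(q)\Big(e^{-x|_p}\,\Theta_{p\lambda}\prod_w\frac{\pi\,\Gamma(1+w)}{\Gamma(w-\hbar)}\Big)_p\,.
\end{equation}
If $f_j$ and $f_j'$ are the phases of $g$ on $\h$ and $\h^*$, the coefficient of $1_g$ in $e^{\pi int_2}s_X(\cO_\h\otimes\lambda)(0)$ is
\begin{equation}\label{Xside}
\chi_\lambda(g^{-1})\prod_{j=1}^n\big(-2\pi i\,e^{\pi if_j'}\big)\frac{\Gamma(1-f_j+t_1)}{\Gamma(f_j'-t_2)}\,.
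\end{equation}
Parallel statements hold for $\h^*$ and $-\sigma$.

\subsection{Analytic continuation}
\begin{prop}\label{contA}
The operators \eqref{bmo} converge near $q=0$. They extend holomorphically to $\tau_P+x$ when $x$ is real and when $-\re x$ is ample.
\end{prop}

\begin{proof}
Since $\pi$ is semismall, the algebra of Lagrangian correspondences is semisimple. An element acting by zero modulo $\hbar$ therefore acts by zero. So we may study the matrices $N_d$ at $\hbar=0$. The relation $N_d1=0$ determines the diagonal entries from the others.

Let $p\neq p'$ and $\ell(v)=(v|_{p'}-v|_p)(\sigma)$. Only unbroken chains of $\sigma$-orbits contribute to $N_d$ at $\hbar=0$ \cite[Section 7.3]{MO}. Hence
\begin{equation}\label{unbroken}
(N_d)_{pp'}\neq0\quad\Longrightarrow\quad d=r\ell\ \text{ for a rational }r\neq0\,.
\end{equation}
Suppose $\ell(\omega)>0$, so $r>0$. The other sign is treated using $-\sigma$. To first order in $\hbar$, the QDE gives
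$$\Lambda_{pp'}=\hbar\sum_{r>0}\frac{r\,q^{r\ell}(N_{r\ell})_{pp'}}{a-r}\,.$$
By Lemma \ref{poles}, the section \eqref{Yside} is holomorphic at $(a,\hbar)=(r,0)$. We take $\lambda=\lambda(p')$ and examine the coefficient of $\hbar$ in the component $p$. The function $\vartheta=\partial_\hbar\Theta_{p\lambda}|_{\hbar=0}$ must have simple poles, and
$$\sum_d(v\cdot d)\,q^d(N_d)_{pp'}=\text{const}\cdot\ell(v)\sum_{r>0}\mathrm{Res}_{a=r}(\vartheta)\,e^{r\ell(x)}\,.$$
The poles of $\vartheta$ lie in $\frac1N\ZZ$ for some $N$. The residues are periodic, and their sum over a period is zero because $\vartheta$ decays at $\pm i\infty$. The series is thus a rational function of $e^{\ell(x)/N}$ with poles only at roots of unity different from 1.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2} in case (A)}
Consider the formal series in $x$
$$\widehat\sU=s_Y(\tau_P+x)\circ\FM^{-1}\circ s_X(x)^{-1}\,.$$
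We must prove $\widehat\sU=\sC^{-1}$.

\vspace{5pt}
\noindent{\em The case $\hbar=0$.} The Stirling series $\Delta$ is 1 by the reflection formula, so \eqref{qrr} gives $\sL^X(x)=e^{-u(x)}$. The vectors \eqref{Xside} become $a^n\epsilon_\lambda$, where the $\epsilon_\lambda$ are constant multiples of the vectors $\rho$, and hence of the idempotents. At $x=0$, the vectors \eqref{Yside} are $a^n$ times constant multiples of the idempotents of $Y$. So $\sU(\tau_P)$ is homogeneous and equals $\sC^{-1}$. It matches the lines of idempotents and preserves the unit. Therefore $u(x)$ acts on $\epsilon_{\lambda(p)}$ by $x|_p$.

\vspace{5pt}
\noindent{\em Poles.} Fix a small irrational $\hbar$. Every point of the $a$-line has the form $t'+r\sigma$ with $t'$ nonresonant and $r$ rational. If $r>0$, the $s_Y(\cF_\lambda)$ are holomorphic there by Lemma \ref{poles}, and the matrix \eqref{Xside} is invertible. If $r<0$, we use $\h^*$. If $r=0$, we use the $E_\rho$. So $\widehat\sU$ is entire in $a$, and has order at most 1 by Lemma \ref{order}.

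\vspace{5pt}
\noindent{\em Growth.} Let $a\to\infty$ with $\arg a=\pm\pi/4$. Choose $\xi=e^{\pm\pi i/4}$, so $a\xi$ is imaginary. For small $x$, the QDE is regular on the path $\tau_P+x-\eta\xi\omega$, $\eta\geq0$, by Proposition \ref{contA}. Along the path, $W=e^{-\eta\xi\omega}\Lambda\,e^{\eta\xi\omega}$ satisfies
$$\frac{dW}{d\eta}=\xi\,e^{-\eta\xi\omega}\,(\omega\star{}-\omega\cup{})\,e^{\eta\xi\omega}\,W\,,\qquad W(\infty)=1\,.$$
As $\hbar$ is small, the coefficient matrix is bounded by $ce^{-c'\eta}$ uniformly in $a$. By \eqref{unbroken}, each off-diagonal entry either tends to zero or oscillates with frequency proportional to $|a|$. We apply the Riemann-Lebesgue lemma to the expansion of $W(0)$ in iterated integrals. Then $\Lambda$ converges, uniformly for small $x$, to a diagonal matrix with entries $e^{\hbar\kappa_p(x)}$. The remaining factors of \eqref{Yside} are controlled by Stirling's formula and the properties of $\Theta$.

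On these rays, $\Ch\cO_\h$ is the Chern character of a line bundle up to exponentially small relative error. By \eqref{qrr} and the case $\hbar=0$, we have, coefficientwise in $x$,
$$e^{x|_p+\pi int_2}\,s_X(\cO_\h\otimes\lambda(p))(x)=a^{n+n\hbar}\big(c_p(\hbar,x)\,\epsilon_{\lambda(p)}+o(1)\big)$$
with $c_p(\hbar,0)=1$. Therefore
$$a^{-\age g}\,\widehat\sU(1_g)|_p\ \longrightarrow\ D_p(\hbar,x)\cdot\big(a^{-\age g}\,\sC^{-1}(1_g)|_p\big)_{\hbar=0}\,,$$
where $D_p(\hbar,0)$ has the form $e^{\kappa\hbar}$. Using $\h^*$, we find limits also on the rays $\arg a=\pm3\pi/4$. By the Phragm\'en-Lindel\"of principle, $\widehat\sU(1_g)|_p$ is a polynomial in $a$ of degree at most $\age g$.

\vspace{5pt}
\noindent{\em Conclusion.} For fixed $\hbar$, the cohomology of $Y$ is filtered by degree, and the associated graded module injects into the cohomology of the fixed points. So $\widehat\sU$ is filtered, with leading part $D\,\sC^{-1}$. In particular, $\widehat\sU1$ is a multiple of $1$, and all the $D_p$ are equal to one scalar $D$.

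The operator $D^{-1}\sC\widehat\sU-1$ now strictly lowers age. Classes of different ages are orthogonal, and $\widehat\sU$ preserves the pairing of Lemma \ref{basic}. The inverse of $\sC\widehat\sU$ is thus triangular in both directions, so $\sC\widehat\sU=D$. Applying the two QDEs to the unit shows that $D$ is independent of $x$. Then $D=e^{\kappa\hbar}$, and \eqref{unit} forces $\kappa=0$. The identity extends to all $\hbar$ by analyticity. \qed

\section{Flops}\label{sec:flops}

\subsection{Procesi bundles in families}
For wreath products and in case (C), all the resolutions are Nakajima varieties $Y_\theta$, see \cite{BC,BCRSW}. The parameter $\theta$ lies in a chamber of $\p_\RR$, where $\p=H^2(Y)$. Varying the moment map gives the universal deformation of $Y_\theta$ over $\p$. These families are isomorphic in codimension 1. The {\em strict transform} of a rigid bundle is formed by deforming the bundle, extending reflexively to the other family, and restricting to the central fiber. We use the following facts.

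\vspace{5pt}
\noindent$\bullet$ The endomorphism algebra of the deformation of $P$ is a symplectic reflection algebra $\mathbf H$, with parameters given by a linear map $\nu_P$ on $\p$. The deformation is the reflexive sheaf defined by $\mathbf He$, where $e$ is the trivial idempotent, so is determined by $\nu_P$. The possible maps $\nu_P$ lie in one orbit of the Namikawa Weyl group $W$ \cite[Section 2]{Lo}.\footnote{The argument is written for wreath products. It applies in case (C) because the spherical algebra gives the pullback of the universal deformation along $\p\to\p/W$ for every $G$ \cite[Theorem 1.4]{Be}.}

\vspace{5pt}
\noindent$\bullet$ All $|W|$ possibilities occur on every $Y$. For wreath products, they are obtained from the construction of \cite{BK} in \cite[Theorem 1.1]{Lo}. In case (C), $W=\ZZ_2^5$. Twisting a bundle of \cite{BK} by the 16 characters of $G$, renormalizing, and dualizing produces 32 bundles with distinct $B$.

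\vspace{5pt}
\noindent$\bullet$ The higher direct images of $\mathcal End(P)$ vanish for every contraction $Y\to\overline Y$ defined by a wall. Indeed, in the construction of \cite{BK}, the reduction of $P$ to large characteristic has the same summands near $\pi^{-1}(0)$ as a splitting bundle of an Azumaya algebra which deforms $\mathrm{Fr}_*\cO_Y$. The latter has no higher direct images, and the claim follows by semicontinuity. Twisting and dualizing preserve the property.

\vspace{5pt}
Fixing $\nu$, we obtain a pair $(Y_\theta,P_\theta)$ for each chamber. The $P_\theta$ are strict transforms of one another, $B$ is independent of $\theta$, and every pair $(Y,P)$ occurs.

\subsection{Crossing a wall}
Let $Y\to\overline Y\leftarrow Y'$ be the flop at the wall of a real root $\alpha\in H_2(Y)$. After applying reflection functors, $\alpha$ is the simple root of a vertex. Let $V_\alpha$ be the space at the vertex, of dimension $k$, and let $W_\alpha$ be the sum of the adjacent spaces and the framing, of dimension $m\geq 2k$. The maps $V_\alpha\rightleftarrows W_\alpha$ define
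$$\varphi:Y\to[Z/GL_m]\,,\qquad Z=T^*Gr(k,m)\,,$$
and the flop is pulled back from the flop $Z\dashrightarrow Z'=T^*Gr(m-k,m)$, compare \cite[Section 11.3]{Na}. The map $\varphi$ is smooth. Indeed, a vector annihilating the image of $d\varphi$ is an infinitesimal gauge transformation at the other vertices which commutes with the other arrows and with $W_\alpha\to V_\alpha\to W_\alpha$. It defines an endomorphism of the framed stable Jordan-H\"older factor, so is zero.

Let $\Phi:H^*_\T(Y)\to H^*_\T(Y')$ be the specialization of the graph of the isomorphism between generic deformations. The only pole of the QDE of $Z$ in $\CC^*$ is at $(-1)^mq^\alpha=1$ \cite[Chapter 11]{MO}.

\begin{defn}
Let $b\notin\frac m2+\ZZ$. A $GL_m\times\CC^*$-equivariant tilting generator $\cE=\bigoplus\cE_j$ on $Z$ is {\em $b$-good} if its strict transform $\bigoplus\cE'_j$ is a tilting generator and each $\Phi s_Z(\cE_j)$ continues to $s_{Z'}(\cE'_j)$ along the line $\im\tau\cdot\alpha=2\pi b$.
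\end{defn}

The condition depends only on the component of $\RR\setminus(\frac m2+\ZZ)$ containing $b$. Twisting by $\cO(1)$ increases $b$ by 1.

\begin{prop}\label{flop}
Let $\cE$ be $b$-good. Then $\Phi$ identifies the QDEs of $Y$ and $Y'$. Suppose $E$ is an equivariant bundle which, locally over $\overline Y$, is a sum of summands of $\varphi^*\cE$. Then $\Phi s_Y(E)$ continues across the wall, along $\im\tau\cdot\alpha=2\pi b$, to the section of the strict transform of $E$.

In particular, if $P^*$ has this property, $b=B\cdot\alpha$, and the QDE is regular on $\tau_P+\p_\RR$, then $\sM$ is the same for $Y$ and $Y'$.
\end{prop}

\begin{proof}
First keep only the curve classes proportional to $\alpha$. The resulting extremal QDE, the correspondence $\Phi$, and the Gamma class are pulled back from $Z$, up to factors from $\overline Y$. So the claim holds for the bundles $\varphi^*\cE_j\otimes\mathcal W$, with $\mathcal W$ pulled back from $\overline Y$. These span localized $K$-theory by Kirwan surjectivity \cite{MN}. Continuation is therefore given by the relative tilting equivalence sending $\varphi^*\cE$ to its strict transform. The equivalence also sends $E$ to its strict transform.

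By deformation invariance \cite{BMO}, any other $N_d$ vanishes unless $d$ is proportional to a root $\beta$, and is then the specialization of the corresponding cycle at a generic point of $\beta^\perp\subset\p$. There the two families agree. Specialization commutes with convolution, so $\Phi N_d=N'_d\Phi$, and the full QDEs agree. The gauge transformation from the extremal to the full QDE is determined recursively by the QDE in the direction of a class on the wall. Its coefficients are Laurent polynomials in $q^\alpha$, and are the same on both sides. The claim for $s_Y(E)$ follows.

For the last statement, we have $\sU'=\Phi\sU$. The leading terms give $\sC=\sC'\Phi$.
\end{proof}

\subsection{The local structure of $P$}
Let $G=F\wr S_n$, for any nontrivial $F$, and let $S$ be the minimal resolution of $\CC^2/F$. If $\mathcal R$ is a Procesi bundle on $S$, the push-forward of $\mathcal R^{\boxtimes n}$ from the isospectral Hilbert scheme is a Procesi bundle on $\Hilb^n(S)$ by \cite{BKR,Ha}. These bundles and their duals have distinct $B$, so they account for all $|W|$ possibilities. If $\beta$ is a root of $S$ and $\delta$ is the class of a Hilbert-Chow fiber, then
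\begin{equation}\label{slopes}
0<|B\cdot\beta|<1\,,\qquad B\cdot\delta=\pm\tfrac12\,.
\end{equation}
For the first claim, note that the tautological bundle has slope $\dim\rho/|F|$ on the curve indexed by $\rho$.

Every resolution is reached from $\Hilb^n(S)$ by small flops at walls
$$\alpha=\beta-d\delta\,,\qquad\beta>0\,,\qquad d=m-2k\geq1\,,$$
see \cite{BC}. At such a wall, $\overline Y$ has connected strata, indexed by $j\geq0$, along which $Y$ is locally the product of a ball and
$$Z_j=T^*Gr(j,2j+d)\,.$$
The strata extend to smooth connected families over $\alpha^\perp\subset\p$.

The restriction of $P^*$ to a slice is a rigid bundle on the germ of $Z_j$. Let $\Sigma_j$ be its set of indecomposable summands. Rigid bundles do not vary in families. Since $d\neq0$, rescaling connects every automorphism of the germ to the connected group $PGL_{2j+d}\times\CC^*$. So $\Sigma_j$ is well defined, and can be computed at any point of the stratum over $\alpha^\perp$. By rigidity, its members extend to $GL_{2j+d}\times\CC^*$-equivariant bundles on $Z_j$, uniquely up to characters.

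\begin{prop}\label{good}
The set $\Sigma_j$ depends only on $j$, $d$, and the signs of $B\cdot\beta$ and $B\cdot\delta$. The sum of its members is $(B\cdot\alpha)$-good.
\end{prop}

\begin{proof}
Deform to a generic point of $\beta^\perp\cap\delta^\perp$. The deformed surface contains a single compact curve, of class $\beta$. Near the curve, the deformation of $\mathcal R$ is a tilting generator containing $\cO$. Its summands are therefore $\cO$ and $\cO(\pm1)$, with the sign determined by $B\cdot\beta$. On the Hilbert scheme of a neighborhood of the curve, the deformation of $P$ thus has the same summands as a Procesi bundle for $\ZZ_2\wr S_n$. The same holds on the small modifications, by taking strict transforms. So we may assume $F=\ZZ_2$. Adding a distant point shows that $\Sigma_j$ is independent of $n$.

For $F=\ZZ_2$, case (A) applies on both sides of the wall. Hence $\sC'^{-1}\sC$ takes $s_Y(E_\rho)$ to $s_{Y'}(E'_\rho)$ along $\tau_P+\p_\RR$. The map $\sC'^{-1}\sC$ is the leading cycle of the kernel of $\FM'^{-1}\FM$. The kernel deforms to the graph, so $\sC'^{-1}\sC=\Phi$. We pass to the extremal limit and localize at a $\T$-fixed point of the stratum $j$ of $\overline Y$. We obtain the identity required for goodness on $Z_j$, with the equivariant parameters restricted to $\T$.

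These restrictions are sufficient as $n$ varies. After reflection functors, $Y$ is a component of $\Hilb(\CC^2)^{\ZZ_2}$, with fixed points indexed by 2-colored partitions. The dimension vector is determined by $d$ up to multiples of $\delta$. Let $r=2j+d$, and choose integers
$$0=x_1<\cdots<x_r\,,\qquad y_1>\cdots>y_r=0$$
with odd consecutive differences. The partition whose addable boxes are the $(x_l,y_l)$ has $r$ addable boxes of one color and no removable box of that color. Adding $j$ copies of the corresponding simple module gives a fixed point of the stratum $j$, for some $n$. The $GL_r$-weights there are $\pm(x_lt_1+y_lt_2)$. Together with $\hbar=t_1+t_2$, they sweep out a Zariski dense set of parameters modulo the center. So the identity holds in each homogeneous degree.

By \eqref{slopes}, the values of $B\cdot\alpha$ for $F$ and for $\ZZ_2$ lie in the same component of $\RR\setminus(\frac d2+\ZZ)$.
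\end{proof}

Let $\cE$ be the sum of the members of $\Sigma_k$, computed for $\ZZ_2\wr S_N$ with $N$ large. Along the stratum $j\leq k$ of $Z_k$, its summands are $\Sigma_j$. So $P^*$ and $\varphi^*\cE$ have the same summands locally over $\overline Y$. By Proposition \ref{flop},
\begin{equation}\label{reduce}
\text{\em statement \eqref{goal} for }\Hilb^n(S)\text{ \em implies \eqref{goal} for every }Y\,.
\end{equation}

We will also need two explicit cases.
\begin{enumerate}
\item[(a)] On $T^*\PP^1$, the bundle $\cO(l)\oplus\cO(l+1)$ is $b$-good for $l<b<l+1$. This is case (A) for the two Procesi bundles of $\CC^2/\ZZ_2$.
\item[(b)] For $d=1$, any $k$, and $|b-l|<\frac12$, there is a $b$-good bundle whose summands on the slice $T^*\PP^2$ are $\cO(l-1),\cO(l),\cO(l+1)$.
\end{enumerate}
For (b), we compute $\Sigma_1$ on $\Sym^2\PP^1\subset\Hilb^2(T^*\PP^1)$. The four line bundles $E_\chi$ have degrees $0,\epsilon,\epsilon',\epsilon+\epsilon'$, where $\epsilon,\epsilon'=\pm1$ and $B\cdot\alpha=(\epsilon+\epsilon')/2$. They already form a tilting generator, so there are no other summands.

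\section{Kleinian singularities and the group of order 32}\label{sec:unit}

\subsection{The walls}
Let $Y$ be a surface of type D or E, or a resolution in case (C). For a surface, the walls are the roots, with local model $T^*\PP^1$.

In case (C), $G$ is generated by five anticommuting involutions $\gamma_1,\ldots,\gamma_5$ whose product is $\pm1$. The 17 conjugacy classes are $1$, $-1$, $\{\pm\gamma_j\}$, and $\{\pm\gamma_j\gamma_l\}$. Let $e_j$ be the exceptional curve over a general point of $V^{\gamma_j}$. The resolutions are hyperpolygon spaces \cite{BCRSW}, whose cohomology is generated by divisors \cite{Ko}. There are five walls $e_j$, with local model $T^*\PP^1$ along a surface of type $D_4$, and sixteen walls $\frac12\sum\pm e_j$, with local model $T^*\PP^2$.

By deformation to the local models $T^*\PP^{m-1}$, formula \eqref{bmo} becomes
\begin{equation}\label{explicit}
v\star{}=v\cup{}-\hbar\sum_\alpha m\,(v\cdot\alpha)\frac{(-1)^mq^\alpha}{1-(-1)^mq^\alpha}\,\Pi_\alpha\,.
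\end{equation}
Here $\Pi_\alpha$ is a projector defined over $\mathbb Q$. Its rank is 5 for the walls $e_j$ and 1 otherwise.

Proposition \ref{flop} applies to $P^*$ at every wall. At the walls $e_j$, we have $(k,m)=(1,2)$ and use (a). For a surface, the extremal statement can be checked by localization over $\overline Y$. Near each fixed component, the contraction is equivariantly isomorphic to one on a surface of type A, where again $(k,m)=(1,2)$.

For the sixteen remaining walls, fix $\nu$ so that $B\cdot e_j=\frac12$. The line bundle $E_\chi$ has degree 1 on $e_j$ if $\chi(\gamma_j)=-1$, and degree 0 otherwise. The set of such $j$ runs over all subsets of even size. If $\alpha=\frac12\sum\pm e_j$ has five, four, or three plus signs, the degrees of the $E_\chi$ on $\alpha$ are
$$\{0,1,2\}\,,\quad\{0,1,2\}\,,\quad\{-1,0,1\}\,,$$
and $B\cdot\alpha$ is $\frac54$, $\frac34$, $\frac14$ respectively. These line bundles give all the local summands of $P^*$, so (b) applies.

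We conclude that the QDE is regular on $\tau_P+\p_\RR$ and that {\em $\sM(t,x)$ is independent of $(Y,P)$}.

\subsection{Unitarity}
By Lemma \ref{basic}, the vectors $x$ which are real in the basis $\{\rho\}$ correspond to imaginary classes on $Y$. Among these, let $\mathfrak A$ be the alcove containing $0$ which is cut out by the poles of \eqref{explicit} at $\tau_P+x$.

\begin{prop}\label{unitary}
For $x\in\mathfrak A$, the matrix $\sM(t,x)$ is entire in $t$ and unitary for imaginary $t$. There are a real orthonormal basis $\psi_l(x)$ and real analytic functions $u_l(x)$, with distinct differentials, for which
$$A\psi_l=du_l\,\psi_l\,,\qquad\det\sM=e^{-t\sum u_l}\,.$$
If all the $u_l(x)$ have the same value $u$, then $\sM(t,x)=e^{-tu}$.
\end{prop}

\begin{proof}
Complex conjugation replaces $\Ch\cF$ by $\Ch\cF^*$, and $\tau_P$ by $\tau_{P^*}$. Since $P$ and $P^*$ define the same $\sM$, we have $\overline{\sM(t,x)}=\sM(\bar t,\bar x)$ in the basis $\{1_g\}$.

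The normalizer of $G$ in $Sp(V)$ contains an element which takes every $g$ to a conjugate of $g^{-1}$. The identity works except in types $D_{\mathrm{odd}}$ and $E_6$, where we use the binary dihedral or octahedral group containing $G$ with index 2. The element permutes the pairs $(Y,P)$, so $\sM$ is equivariant for $1_g\mapsto1_{g^{-1}}$. Hence $\sM$ is real in the basis $\{\rho\}$ for real $t$ and $x$. By \eqref{conical}, $\sM$ is unitary for imaginary $t$. The $A_v$ are commuting real symmetric matrices with cyclic vector $1$, so have simple joint spectrum. Let the $\psi_l$ be their eigenvectors.

By Lemma \ref{poles}, $\sM$ can have poles only at negative rational $t$. There we apply the lemma to the compactly supported classes $\FM^{-1}(\cO_0\otimes\rho)$. The sections $s_X(\cO_0\otimes\rho)$ have factors $\prod_j\Gamma(f_j-t)^{-1}$, so form a basis for $t<0$. Thus $\sM$ is entire, and has finite order by Lemma \ref{order}.

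The second part of Lemma \ref{poles} shows that
\begin{equation}\label{shift}
\mathsf S(t)=(\sM\Delta)(t+1)\cdot(\sM\Delta)(t)^{-1}=\mathsf S_0+\mathsf S_1/t+\cdots
\end{equation}
is rational and regular at $\infty$. So $\sM$ is bounded on $\re t=1$, and therefore on the strip $0\leq\re t\leq1$. If $r$ is the spectral radius of $\mathsf S_0$, iteration gives
$$\|\sM(t,x)\|\leq c_\varepsilon(r+\varepsilon)^{\re t}\,,\qquad\re t\geq0\,.$$
An entire function $h$ of finite order with such a bound and with $h(t)h(-t)=1$ is $\pm e^{ct}$. In particular, $\det\sM=e^{ct}$ and $\det\mathsf S_0=e^c$.

The QDE implies $[A,\mathsf S_0]=0$ and $d\mathsf S_0=-A\mathsf S_0-[A,\mathsf S_1]$. Define $u_l$ by $\mathsf S_0\psi_l=\pm e^{-u_l}\psi_l$. The two displayed formulas follow. If all $u_l$ equal $u$, the Phragm\'en-Lindel\"of principle shows that $e^{tu}\sM$ has norm at most 1 in the right half-plane. Its determinant is 1, so it is unitary there, and hence constant.
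\end{proof}

Taking the trace in \eqref{explicit}, we find
\begin{equation}\label{trace}
\sum_lu_l=\sum_\alpha2m\,\mathrm{rk}(\Pi_\alpha)\log|1-(-1)^mq^\alpha|+\text{an affine function of }x\,.
\end{equation}
The sum tends to $-\infty$ at the boundary of $\mathfrak A$.

\subsection{The orbifold point}
\begin{prop}\label{point}
We have $\sM(t,0)=1$.
\end{prop}

\begin{proof}
Let $Y$ be a surface of Picard rank $r$. The functions $u_l$ define a map
$$\mathfrak A\to\RR^{r+1}/\RR(1,\ldots,1)\,.$$
Since $A_v1=v$ is orthogonal to $1$, zero lies between the extreme eigenvalues of $A_v$. So $|v|$ and $|\mathrm{tr}A_v|$ are bounded by a constant times the difference of those eigenvalues. The map is therefore a local diffeomorphism. Along the lift of a segment, $x$ and $\sum u_l$ have bounded derivative, so the lift stays in a compact subset of $\mathfrak A$ by \eqref{trace}. Lifting a segment which ends at the origin, we find a point $x$ where all the $u_l$ agree. There $\sM=e^{-tu}$. Comparison with \eqref{unit} gives $u=0$ and $x=0$.

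In case (C), we compute the real parts of the diagonal entries of $\partial_t\sM(0,0)$ in the basis $\{1_g\}$. The characters of $G$ are rational, so each $\sC^{-1}1_g$ is a multiple of a rational class. The factor $e^{-\tau_P}$ and the Chern characters therefore make imaginary contributions. With $\psi=\Gamma'/\Gamma$, the Gamma classes contribute $\sum_j(\psi(1)-\psi(1-f_j))$. This is
$$0\,,\quad8\log2\,,\quad4\log2\,,\quad12\log2\qquad\text{for}\quad g=1\,,\ -1\,,\ \gamma_j\,,\ \gamma_j\gamma_l\,.$$
At $\tau_P$, we have $q^{e_j}=-1$, and $q^\alpha=\pm i$ for the other walls. By \eqref{explicit}, the contribution of $\Lambda$ is that of
$$-4\log2\sum_j\Pi_{e_j}-3\log2\sum_{\alpha\neq e_j}\Pi_\alpha\,.$$
The real part of the trace is thus
$$(8+5\cdot4+10\cdot12-4\cdot25-3\cdot16)\log2=0\,,$$
so $\sum u_l(0)=0$. The class $\sC^{-1}1_{\gamma_j}$ is a multiple of an exceptional divisor. It is fixed by $\Pi_{e_j}$ and killed by the other projectors. So its diagonal entry also has real part zero.

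Twisting $P$ by a character $\chi$ and renormalizing conjugates $\sM$ by the operator $1_g\mapsto\chi(g)1_g$. Hence $\sM$ is equivariant for the group of 16 characters. The line through $1_{\gamma_j}$ is an isotypic component, so $\sM(t,0)$ acts on it by a scalar. As for the determinant, the scalar is $e^{ct}$ with $c$ real, and we have just shown $c=0$.

The group of characters permutes the 17 components of $1$ along the $\psi_l(0)$. The invariant subspace has dimension 2, so the orbits have sizes 16 and 1. The span of the large orbit contains $1_{\gamma_j}$, so $u_l(0)=0$ on that orbit. The last value vanishes because the sum does. Proposition \ref{unitary} completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2} for surfaces and in case (C)}
By \eqref{shift} and Lemma \ref{recog}(ii), we need only show that the $\psi_l(0)$ are the vectors $\pm\rho$.

We first find a facet of $\mathfrak A$ and a representation $\rho_0$ such that the sections $s_Y(E_\rho)$, for $\rho\neq\rho_0$, have no monodromy around the facet. For a surface, let $P^*$ be the tautological bundle and let $\alpha$ be the curve indexed by a nontrivial $\rho_0$. The other $E_\rho$ are trivial near the curve. Proposition \ref{flop} and (a) apply to them on both sides of $b=0$.

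In case (C), let $\alpha=\frac12\sum e_j$, and choose $Y$ adjacent to this wall. By Proposition \ref{point}, $e^{-\tau_P}\Gamma_Y\Ch P^*=32$ in ordinary cohomology. If $\cO(l)$ has multiplicity $a_l$ in $P^*|_{\PP^2}$ and $h$ is the hyperplane class, then
$$\sum_{l=0}^2a_l\,e^{2\pi i(l-5/4)h}=32\Big(\frac{\sin\pi h}{\pi h}\Big)^3\pmod{h^3}\,.$$
So $(a_0,a_1,a_2)=(1,22,9)$. We take $\rho_0$ trivial. The other $E_\rho$ involve only $\cO(1)$ and $\cO(2)$, and (b) applies to them on both sides of $b=\frac32$. The hyperplane $b=\frac32$ is a facet, as one sees by increasing all five slopes equally from $\frac12$ to $\frac35$.

The local exponents at the facet are $0$ and $-m\hbar$, so these sections are holomorphic there. We apply Gronwall's inequality on a small circle around the facet and the maximum principle inside. For $\rho\neq\rho_0$, the function $\sM(t,x)\Delta(t)\rho$ then has exponential type at most $c$ in the right half-plane, with $c$ independent of $x$ near a general point of the facet. It is also bounded on the imaginary axis. Shifting the contour shows that its mean against $e^{tu}$ along that axis vanishes whenever $u<-c$.

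By \eqref{trace}, we can choose such an $x$ with the $u_l(x)$ distinct and one of them less than $-c$. Write the QDE on the segment from $0$ to $x$ in the frame $\psi_l$. The Riemann-Lebesgue lemma gives
$$\sM(t,x)=\sum_le^{-tu_l(x)}\psi_l(x)\psi_l(0)^T+o(1)\,,\qquad t\to\pm i\infty\,.$$
So some $\psi_l(0)$ is orthogonal to every $\rho\neq\rho_0$, and equals $\pm\rho_0$. Varying the curve, or twisting by characters in case (C), we obtain all the basis vectors but one. The last is determined by orthogonality. \qed

\section{Wreath products}\label{sec:wreath}

\subsection{Fock space}
Let $G=F\wr S_n$ be as in case (B), and let $\mathcal S=[\CC^2/F]$. By \eqref{reduce}, we may assume $Y=\Hilb^n(S)$. Complex conjugation exchanges $P$ and $P^*$, so we may assume $P$ is the push-forward of $\mathcal R^{\boxtimes n}$. Then $\FM$ is the composition
$$D^b_\T(\Hilb^n(S))\to D^b_\T(\Sym^n(S))\to D^b_\T(\Sym^n(\mathcal S))\,.$$

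For a Frobenius algebra $H$, let $\Fock(H)$ be the symmetric algebra on elements $p_k(h)$, linear in $h\in H$, for $k\geq1$. Summing over $n$, the cohomology of $X$ is $\Fock(H^*_{\mathrm{CR},\T}(\mathcal S))$. The cohomologies of $\Sym^n(S)$ and $Y$ are both $\Fock(H^*_\T(S))$, with the Nakajima operators rescaled as in \cite{BG,PT}. We identify the two Fock spaces using the isometry $\sC$ of $S$. Let $H^\perp$ be the orthogonal complement of the unit, so
$$\Fock=\Fock(\CC1)\otimes\Fock(H^\perp)\,.$$
We write $\tau=\tau_P+x+y\,\mathsf e$, where $x\in H^2(S)$ and $\mathsf e$ is the class of transpositions.

The QDE of $Y$ has two parts. The {\em punctual} part involves only multiples of $\delta$. By localization, it depends only on the formal neighborhood of $S^\T$, as does the first functor above. That neighborhood also lies in a toric surface, the disjoint union of $T^*\PP^1$ and copies of $\CC^2$. We localize there with the full torus and apply case (A) for symmetric groups. The punctual QDE is then regular on $\tau_P+\p_\RR$, and at $y=0$ its section associated to a class $\cF$ on $\Sym^n(S)$ is
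\begin{equation}\label{punctual}
e^{-\tau_{\mathcal R}-x}\,\Gamma_{\Sym^n(S)}\Ch\cF\,.
\end{equation}

The remaining part of $v\star$ was computed by Maulik and Oblomkov \cite{MOb}, whose last section treats types D and E. Up to a normalization fixed by the case $n=1$, it is
\begin{equation}\label{mob}
\hbar\,\partial_v\sum_{\beta>0}\sum_{k\in\ZZ}:\!e_{-\beta}(k)e_\beta(-k)\!:\,\log\big(1-(-q^\delta)^kq^\beta\big)\,.
\end{equation}
The operators act only on the factor $\Fock(H^\perp)$, the weight zero part of the basic representation of the affine Lie algebra. By \eqref{slopes}, the full QDE is regular on $\tau_P+\p_\RR$. So we may continue first to $y=0$, with all $q^\beta$ small, and then along $y=0$.

\subsection{Proof of Theorem \ref{thm2}}
On $y=0$, we have $q^\delta=-1$. The sum over $k$ in \eqref{mob} becomes the zero mode of $\frac12:\!\beta(z)^2\!:$. For $v\in H^2(S)$, the operator $v\star$ is therefore the derivation
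\begin{equation}\label{deriv}
p_k(h)\mapsto k\,p_k(v\star h)\,.
\end{equation}

Let $\mathsf a_k$ multiply classes of degree $j$ by $k^j$, with $t$ of degree 1. For a class $\cF$ on $S$ or $\mathcal S$, let $p_k[\cF]$ be $\cF^{\boxtimes k}$ twisted by the power sum virtual representation of $S_k$. Induction products of such classes span the localized $K$-theory of the symmetric products. The second functor above takes $p_k[\cF]$ to $p_k[\FM\,\cF]$. For both $S$ and $\mathcal S$, the Gauss multiplication formula gives
$$\Gamma\Ch p_k[\cF]=c_k\,p_k\big(\mathsf a_k(\Gamma\Ch\cF)\big)\,,\qquad c_k=(2\pi)^{k-1}k^{-1-k\hbar}\,.$$

By \eqref{deriv}, products of the classes $c_k\,p_k(\mathsf a_ks_S(\cF))$ are flat along $y=0$. Their leading terms as $q^\beta\to0$ are \eqref{punctual}. So they are the sections $s_Y$ of the corresponding products of the $p_k[\cF]$. In terms of class functions, $\sM(t,x)$ at $y=0$ is thus the algebra automorphism
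\begin{equation}\label{sym}
p_k(h)\mapsto p_k\big(\sM_S(kt,x)h\big)\,.
\end{equation}
By Proposition \ref{point}, $\sM(t,0)=1$. Proposition \ref{flop} transfers the identity to every $Y$. \qed

\subsection{Proof of Theorem \ref{thm1}}
By the same multiplication formula, $\Delta$ takes $p_k(h)$ to a scalar series $1+O(1/t)$ times $p_k(\Delta_S(kt)h)$. The irreducible characters of $G$ are products of Schur functions in the variables $p_k(\rho)$, for $\rho$ irreducible over $F$. So the automorphism $p_k(\rho)\mapsto e^{ktu_\rho}p_k(\rho)$ is diagonal in that basis. Equations \eqref{qrr} and \eqref{sym}, with Theorem \ref{thm1} for $S$, now verify condition (i) of Lemma \ref{recog}. Hence $\sM=\sL^X$ on $y=0$.

To move in the direction $y$, we use a vanishing result on $X$.

\begin{lem}\label{vanish}
Consider a genus $0$ invariant of $X$ with insertions $1_g$, $1_{g'}$, and $k+1\geq2$ classes of age $1$. A component of the moduli space with monodromy group $G_0$ contributes only if $V^{G_0}=V^g=V^{g'}$.
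\end{lem}

\begin{proof}
The space of covers has dimension $k$, and the obstruction bundle has rank
$$\age g+\age g'+k+1-\codim V^{G_0}\,.$$
If the rank exceeds $k$, the conclusion follows from $\codim V^g=2\age g$. If the rank is less than $k$, the integral vanishes.

Suppose the rank is $k$. The first cohomology of the local system $V$ on the curves is a flat orthogonal bundle of rank $2k$. The obstruction bundle is dual to a maximal isotropic subbundle, so its top Chern class is the Pfaffian class up to sign. The connection has logarithmic poles along the boundary with nilpotent residues. The Atiyah class is given by the residues \cite[Appendix B]{EV}, and the polarized Pfaffian vanishes on commuting nilpotent elements. So the top Chern class is zero.
\end{proof}

The pointwise stabilizer of $V^g$ is $(F\wr S_l)\times\prod_jS_{\mu_j}$, where the $\mu_j$ are the lengths of the cycles of $g$ with trivial product in $F$. By Lemma \ref{vanish}, the corrections to the Chen-Ruan product are computed in this group. If reflections from two factors occur, the obstruction bundle is pulled back from a space of dimension less than $k$. So the correction is the sum of the corrections for the factors.

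The Chen-Ruan product by $\mathsf e$ on $\Fock(H)$ is the cut-and-join operator $\mathsf W(H)$. It is cubic in the creation and annihilation operators, with coefficients $(h_1h_2,h_3)$, see \cite{QW}. For $\Sym^n(\CC^2)$, the correction multiplies each factor $p_k(1)$, as a derivation, by a series $\hbar\phi_k(y)$ \cite{BG,OP1}. Let $\mathsf D$ be this derivation on $\Fock(\CC1)$. On $X$, we conclude
$$\mathsf e\star{}=\mathsf W(H^*_{\mathrm{CR},\T}(\mathcal S))+\mathsf D\otimes1+1\otimes(\cdots)\,.$$
On $Y$, localization of the punctual part and \eqref{mob} give the same expression with $\mathsf W(H^*_\T(S))$. The two cubic forms agree when one argument is the unit. So the difference of the operators $\mathsf e\star$ on $Y$ and $X$ is $1\otimes\mathsf N(x,y)$, where $\mathsf N$ acts on $\Fock(H^\perp)$ and kills the vacuum.

We prove $\mathsf N=0$ by induction on the order in $y$. Suppose $\mathsf N=y^j\mathsf N_j+\cdots$. For $v\in H^2(S)$, the two operators $v\star$ agree at $y=0$. The relation $\partial_y(v\star)=\partial_v(\mathsf e\star)$ shows that they agree modulo $y^{j+1}$. Commutativity of the two quantum products then implies that $1\otimes\mathsf N_j$ commutes with \eqref{deriv}. In particular, it commutes with the part of \eqref{deriv} which replaces $p_k(1)$ by $k\,p_k(v)$. Evaluating on $p_k(1)\otimes f$ gives
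$$\mathsf N_j\big(p_k(v)f\big)=p_k(v)\,\mathsf N_j(f)\,.$$
The $p_k(v)$ generate $\Fock(H^\perp)$ from the vacuum, so $\mathsf N_j=0$.

The two QDEs therefore agree, and \eqref{goal} holds for $\Hilb^n(S)$. By \eqref{reduce}, it holds for every $Y$ and $P$. \qed

\end{document}
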